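\documentclass[11pt]{scrartcl}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\semi}{\mathrm{sf}}
\newcommand{\twist}{\mathrm{twist}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{The twistorial metric on the moduli space of weakly parabolic Higgs bundles: a short proof of the decay rate}
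\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A theorem of Holdt says that the Fock--Goncharov coordinates on the moduli space of weakly parabolic $SL(2,\mathbb{C})$-Higgs bundles define a hyperk\"ahler metric which approaches the semiflat metric at the rate $e^{-2\pi R|Z_\mu|}$ predicted by Gaiotto, Moore and Neitzke. We give a short proof. The coordinates are estimated in the supremum norm by one Cauchy integral over finitely many rays. Their logarithms are harmonic for a Ricci-flat metric, so the Cheng--Yau inequality supplies the derivatives. The proof works on the whole regular locus and identifies the twistorial metric with the $L^2$-metric.
\end{abstract}

\tableofcontents

\section{Introduction}

D.~Gaiotto, G.~Moore and A.~Neitzke (GMN) proposed in \cite{GMN10,GMN13a} to recover the hyperk\"ahler metric on a moduli space $\cM$ of Higgs bundles from the Fock--Goncharov coordinates \cite{FG06} of the flat connections $\nabla(\zeta)=\frac R\zeta\Phi+d_A+R\zeta\Phi^*$. They predicted that on the regular locus $\cM'$ this metric differs from the explicit semiflat metric $g_\semi$ by $O(e^{-2\pi R|Z_\mu|})$ as $R\to\infty$. Here $Z_\mu=\frac1\pi\oint_\mu q^{1/2}$ is the smallest period of $q=-\det\Phi$ whose Donaldson--Thomas invariant $\Omega(\mu)$ is nonzero. The exponent is at most $4R\ell$, where $\ell$ is the length of the shortest saddle connection of $q$ that is not a loop around a pole (section \ref{sec:short}).

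Most work on this prediction deals directly with the $L^2$-metric. On closed surfaces polynomial decay was proved in \cite{MSWW19}, and exponential decay in \cite{DN19,Fre20}. T.~Mochizuki \cite{Moc24} reached $O(e^{-4aR})$ for all $a<\ell/2$, and for all $a<\ell$ up to a term that is linear in a certain holomorphic $1$-form $\eta$ on the spectral curve. For parabolic bundles, \cite{FMSW22} proves exponential decay, with the predicted rate for strongly parabolic bundles on the four-punctured sphere.

The construction of GMN itself was taken up by M.~Holdt \cite{Hol21} for weakly parabolic bundles. His main result, Theorem 1.3 there, gives a twistorial hyperk\"ahler metric with the predicted rate, away from the walls of marginal stability and from differentials with a certain kind of ring domain. His argument starts from the gluing theorem of \cite{FMSW22} and develops a theory of Volterra equations with parameters in order to differentiate flat sections along $\cM$. It then follows the coordinates through their possibly infinitely many jumps, derives the integral equation of GMN, and differentiates that equation.

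Our proof uses none of these steps. Sections \ref{sec:higgs} and \ref{sec:traj} contain the definitions and one lemma of flat geometry. In section \ref{sec:local} the maximum principle shows that $\nabla(\zeta)$ is almost diagonal away from the zeros of $q$, and in section \ref{sec:coord} a scalar Riccati equation produces the coordinates $\cX_\gamma$. In section \ref{sec:RH} we compare the coordinates of two nearby angles directly, without asking how the triangulation changes in between. Finitely many comparisons take us around the $\zeta$-plane, and Cauchy's formula gives the first result.

\begin{theorem}\label{thm:coord}
Let $q_0$ have simple zeros, let $\vartheta$ be a generic angle for $q_0$, and let $\ell=\ell(q_0)$. For each cycle $\gamma$, uniformly on the Hitchin fiber over $q_0$ and on the ray $\arg\zeta=\vartheta$,
\[
\cX_\gamma=\pm\Big(1+O\big(R^{-1/2}e^{-4R\ell}\big)\Big)\exp\Big(\frac R\zeta\pi Z_\gamma+i\theta_\gamma+R\zeta\pi\overline{Z_\gamma}\Big)\qquad(R\to\infty).
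\]
\end{theorem}

The metric involves the derivatives of the coordinates along $\cM$. The main simplification is that these need no separate asymptotic analysis. The function $\log\cX_\gamma$ is holomorphic for one of the K\"ahler structures of the Ricci-flat $L^2$-metric. It is therefore harmonic, and bounds on harmonic functions imply bounds on their gradients. This leads in section \ref{sec:metric} to the main theorem.

\begin{theorem}\label{thm:main}
\begin{enumerate}
\item For every $R>0$ the twistorial construction of GMN defines a hyperk\"ahler metric $g_\twist$ on $\cM'$, and $g_\twist=g_{L^2}$.
\item For every $q_0$ with simple zeros there are $C,R_0$ such that for $R\ge R_0$, and for all tangent vectors $v$ to $\cM$ at points of the fiber over $q_0$,
\[
|g_\twist(v,v)-g_\semi(v,v)|\le C\,R^{-1/2}e^{-4R\ell(q_0)}\,g_\semi(v,v).
\]
In particular $g_\twist-g_\semi=O(e^{-2\pi R|Z_\mu|})$.
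\end{enumerate}
\end{theorem}

This contains Holdt's theorem,\footnote{We measure the difference with $g_\semi$, as in \cite{Moc24}. In coordinates independent of $R$ the coefficients of $g_\semi$ carry factors $R^{\pm1}$, and so do the resulting bounds. The exponent does not depend on this convention.} without the restrictions on $q_0$. It also contains the equality $g_\twist=g_{L^2}$, for which \cite{Hol21} records a plan due to Neitzke. We do not prove the integral equation, since we have no use for it.

Several ingredients are borrowed. The small flat sections, the reality condition and the use of a Riemann--Hilbert problem are due to GMN. The description of the coordinates as holonomies of a line bundle comes from \cite{GMN13b,HN16}. Their Darboux property is known \cite{GMN13a,GMN13b,HN16}, and our proof of it adapts the argument by abelianization to $L^2$-harmonic forms. Lemma \ref{lem:decouple} is the rank two case of estimates of Simpson \cite{Sim90} and Mochizuki \cite{Moc16}, and the form $\eta$ is the one from \cite{Moc24}. We prove these facts where we need them. Interior estimates for Ricci-flat metrics are used in \cite{Cao26} for a related purpose, to pass from $C^0$ to $C^\infty$ closeness of two metrics. What we quote without proof is the construction of $g_{L^2}$ and $g_\semi$ (section \ref{sec:higgs}), the strip decomposition of a quadratic differential (section \ref{sec:strips}) and the Cheng--Yau inequality.

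\section{Parabolic Higgs bundles}\label{sec:higgs}

This section fixes the notation and recalls the two metrics to be compared. The setting is that of \cite{FMSW22,Hol21}.

\subsection{The moduli space and its \texorpdfstring{$L^2$}{L2}-metric}

Let $\cC$ be a compact Riemann surface of genus $g$, let $D\subset\cC$ consist of $n\ge1$ points with $3g-3+n>0$, and put $\cC'=\cC\setminus D$. At each $p\in D$ fix $\sigma_p\ne0$ and generic weights $0<\alpha_1<\alpha_2<1$ with sum $1$. Let $\cM$ be the moduli space of stable parabolic Higgs bundles $(E,\Phi)$ of rank $2$, parabolic degree $0$ and fixed determinant. Here $\Phi$ is traceless with simple poles on $D$, and its residues preserve the flags and have eigenvalues $\pm\sigma_p$.

Let $R>0$. By \cite{Sim90} there is a unique metric $h$ on $E|_{\cC'}$ which induces the fixed flat metric on $\det E$, is comparable to $\operatorname{diag}(|z|^{2\alpha_1},|z|^{2\alpha_2})$ in a holomorphic frame adapted to the flag at each $p$, and whose Chern connection $d_A$ satisfies $F_A+R^2[\Phi,\Phi^*]=0$. The connections
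\[
\nabla=\nabla(\zeta)=\tfrac R\zeta\Phi+d_A+R\zeta\Phi^*,\qquad\zeta\in\mathbb{C}^\times,
\]
are flat. They all induce the same unitary connection on $\det E$, which has trivial holonomy around each $p$.

We use the gauge-theoretic construction of $\cM$ in the following form (\cite{Nak96}, \cite[\S\S4--5]{BB04}; see also \cite[\S2.3]{FMSW22}). Near any point of $\cM$ the solutions form a smooth family on a fixed Hermitian bundle. At that point the derivative $(\dot A,\dot\Phi)$ in a direction $v$ is the $L^2$-harmonic representative of $v$, and it is $O(|z|^{\epsilon-1}|dz|)$ near $D$ for some $\epsilon>0$. The metric
\[
g_{L^2}(v,v)=\frac1{4\pi^2R}\big(\|\dot A\|^2+2R^2\|\dot\Phi\|^2\big)
\]
is hyperk\"ahler. Its complex structure $I$ multiplies $\dot A^{0,1}$ and $\dot\Phi$ by $i$, and its complex structure $I_\zeta$ multiplies $\dot\nabla(\zeta)$ by $i$. The holomorphic symplectic form for $I_\zeta$ is
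\[
\varpi_{L^2}(\zeta)(v_1,v_2)=-\frac1{4\pi^2R}\int_{\cC}\tr\big(\dot\nabla_1\wedge\dot\nabla_2\big).
\]
Expanding this expression shows that
\begin{equation}\label{eq:recover}
g_{L^2}(v,v)=\Re\varpi_{L^2}(\zeta)(v,Iv)\qquad\text{for }|\zeta|=1.
\end{equation}

\subsection{Spectral data and the semiflat metric}

The differentials $q=-\det\Phi$ form a finite-dimensional affine space $\cB$, on which we fix a norm. Let $\cB'$ be the set of those with simple zeros and $\cM'$ its preimage. The map $\cM'\to\cB'$ is proper. For $q\in\cB'$ let $\Sigma\to\cC$ be the compact double cover on which $q=\lambda^2$, and let $\iota$ be its involution. We call the ramification points \emph{zeros} and the points over $D$ \emph{punctures}, and write $\Sigma^\circ$ for the complement of both. Lengths and pointwise norms refer to the flat metric $|q|$, in which a neighborhood of a pole is a half-infinite cylinder. The distance to the set of zeros is denoted by $r$.

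On $\Sigma^\circ$ we have $\Phi=\varphi\lambda$ with $\varphi^2=1$, and $E=L_+\oplus L_-$ with $\varphi=\pm1$ on $L_\pm$. The bundle $L_+$ extends to a line subbundle of the pullback of $E$ to $\Sigma$. It has a unique logarithmic connection $\nabla^\infty$ with unitary holonomy whose residue is $\frac12$ at each zero and is the parabolic weight of $L_+$ at each puncture. This is the limiting configuration of \cite{FMSW22}. For a closed curve $\gamma$ in $\Sigma^\circ$ let $e^{-i\theta_\gamma}$ be its holonomy and let $Z_\gamma=\frac1\pi\oint_\gamma\lambda$. With $\Lambda=\frac R\zeta\lambda+R\zeta\bar\lambda$, the inverse holonomy of $\nabla^\infty+\Lambda$ is
\[
\cX^\semi_\gamma=\exp\big(\tfrac R\zeta\pi Z_\gamma+i\theta_\gamma+R\zeta\pi\overline{Z_\gamma}\big).
\]

Suppose that functions $\cX_\gamma$ on an open subset of $\cM'$ depend multiplicatively on $\gamma\in H_1(\Sigma^\circ;\mathbb{Z})$ and are locally constant when $\gamma$ is a small loop around a zero or a puncture. Then $d\log\cX(v)$ is a class in $H^1(\Sigma;\mathbb{C})$, and we define
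\begin{equation}\label{eq:varpi}
\varpi(v_1,v_2)=-\frac1{4\pi^2R}\int_\Sigma d\log\cX(v_1)\wedge d\log\cX(v_2).
\end{equation}
All classes that occur below are odd under $\iota$. So $\varpi$ is the form $\frac1{8\pi^2R}\sum\epsilon_{ij}\,d\log\cX_{\gamma_i}\wedge d\log\cX_{\gamma_j}$ of GMN, where $\epsilon_{ij}$ is the inverse of the intersection matrix of a basis of odd cycles. As in \cite{Hol21}, a hyperk\"ahler metric is \emph{twistorial} if its holomorphic symplectic forms arise in this way.

For $\cX^\semi$ the class $d\log\cX^\semi(v)$ has the harmonic representative $\frac R\zeta\dot\lambda+i\dot\theta+R\zeta\overline{\dot\lambda}$. Here $\dot\lambda=\dot q/2\lambda$ is holomorphic and $\dot\theta$ is real. The complex structure $I$ multiplies $\dot\lambda$ and $\dot\theta^{0,1}$ by $i$.\footnote{Locally on $\cM'$ there are connections on $L_+$ with the same residues which vary holomorphically and equal $\nabla^\infty$ at a given point. They differ from $\nabla^\infty$ by holomorphic forms, which do not affect $\dot\theta^{0,1}$ at that point.} The semiflat metric is given, for any $|\zeta|=1$, by
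\begin{equation}\label{eq:sf}
g_\semi(v,v)=\Re\varpi^\semi(\zeta)(v,Iv)=\frac{\|\dot\theta\|^2+2R^2\|\dot\lambda\|^2}{4\pi^2R}=\frac{\|d\log\cX^\semi(v)\|^2}{4\pi^2R}.
\end{equation}

\section{Trajectories, decorations and their coordinates}\label{sec:traj}

Nothing in this section involves Hitchin's equation. We recall the coordinates attached to a quadratic differential and an angle, and then prove the lemma from which the exponent $4\ell$ will come.

\subsection{\texorpdfstring{$\vartheta$}{Theta}-trajectories and strips}\label{sec:strips}

A path $c$ in $\Sigma$ has \emph{direction} $\vartheta$ if $\lambda(\dot c)\in e^{i\vartheta}\mathbb{R}_{>0}$. Its projection to $\cC$ is a $\vartheta$-trajectory. A \emph{saddle connection} is a trajectory from a zero to a zero. The angle $\vartheta$ is \emph{generic} if no saddle connection has this direction, which excludes countably many angles.

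For generic $\vartheta$ the following holds \cite{Str84}, \cite[\S\S3,5]{BS15}. The three $\vartheta$-trajectories at each zero run into poles. They cut $\cC'$ into finitely many strips, each isometric to some $\{0<\Im w<H\}$ and with exactly one zero on each boundary line. This picture persists, and moves continuously, under small changes of $(q,\vartheta)$. The midlines of the strips are the edges of the $\vartheta$-triangulation. Each strip is crossed by a saddle connection between its two zeros, and these saddle connections cut $\cC$ into polygons $P_p$, one around each pole $p$.

The \emph{ray} from $x\in\Sigma^\circ$ is the maximal path of direction $\vartheta$ starting at $x$. Let $W=W_\vartheta$ be the set of points whose ray ends in a zero; its components are the \emph{walls}. All other rays run into punctures, and $W\cap\iota W=\emptyset$.

\subsection{Fock--Goncharov coordinates as holonomies}\label{sec:FG}

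A \emph{decoration} of $\nabla$ is a choice of a flat line subbundle $S_p\subset E$ on a punctured neighborhood of each pole. Transporting these lines backwards along the rays gives a flat line subbundle $S\subset E$ over $\Sigma^\circ\setminus W$. The decoration is \emph{transverse} if $S\ne\iota^*S$ on every strip.

\begin{definition}
For a transverse decoration let $\cL$ be the flat line bundle on $\Sigma^\circ$ obtained by gluing $S$ over $\Sigma^\circ\setminus W$ to $E/\iota^*S$ over $\Sigma^\circ\setminus\iota W$ by the projection. Let $\cX_\gamma=\cX^\vartheta_\gamma$ be its inverse holonomy along $\gamma$.
\end{definition}

Thus $\cL$ is $S_p$ on one sheet over $P_p$ and $E/S_p$ on the other. Take an edge of the triangulation, and let flat sections $s_1,\dots,s_4$ span the decorations $S_1,\dots,S_4$ at the vertices of its quadrilateral, the edge being the diagonal $13$. Along a lifted loop around the two zeros of the quadrilateral, $\cL$ is successively $S_1,E/S_2,S_3,E/S_4$. Its holonomy is therefore
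\[
\frac{(s_1\wedge s_2)(s_3\wedge s_4)}{(s_2\wedge s_3)(s_4\wedge s_1)}.
\]
Up to sign this is the Fock--Goncharov coordinate of the edge. So for odd cycles the $\cX_\gamma$ are, up to sign, the coordinates of \cite{GMN13a,Hol21}.

The wedge product gives a flat isomorphism
\begin{equation}\label{eq:det}
\cL\otimes\iota^*\cL\cong\det E.
\end{equation}
In particular $\cX_\gamma=\pm1$ for a small loop around a zero.

\subsection{Short saddle connections}\label{sec:short}

\begin{definition}
A \emph{pole loop} is a closed saddle connection which is the boundary of a half-infinite cylinder around a pole. We write $\ell(q)$ for the least length of a saddle connection that is not a pole loop.
\end{definition}

This number is finite, as there are at least two zeros. In the conventions of \cite[\S7.1]{Hol21}, a saddle connection between distinct zeros gives a charge with $\Omega=1$. A closed one has angle $\pi$ on one side. Unless it is a pole loop, it bounds on that side a ring domain of finite height, which gives a charge with $\Omega=-2$. In both cases $\pi|Z|$ is twice the length. Hence
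\begin{equation}\label{eq:rate}
2\pi|Z_\mu|\le4\ell(q),
\end{equation}
whichever value of $\Omega$ one assigns to pole loops.

From now on fix $q_0\in\cB'$ and put $\ell=\ell(q_0)$. A straight line entering the cylinder of a pole loop never leaves it. So the closed discs bounded by pole loops meet only in zeros, and their preimage in $\Sigma$ is a disjoint union of bouquets of discs. We can therefore choose closed curves $\gamma_j\subset\Sigma^\circ$ which form a basis of $H_1(\Sigma;\mathbb{Z})$ and avoid this preimage. Let $G\subset\cC'$ be a compact neighborhood of their projections which meets no zero and no pole loop of $q_0$. For $q$ near $q_0$ we use the corresponding lifts of the same projections.

Given an angle $\psi$, the \emph{height} of a path $c$ is $\hgt(c)=\Re\big(e^{-i\psi}\int_c\lambda\big)$.

\begin{lemma}\label{lem:height}
For every $\psi$ there is $\delta\in(0,\frac\pi6)$ with the following property. Let $|q-q_0|<\delta$, and let $c$ be a piecewise straight path from a zero to a zero on the spectral curve of $q$. If the projection of $c$ meets $G$ and all its directions are within $\delta$ of $\psi$, then
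\[
\hgt(c)\ge\ell-|q-q_0|/\delta.
\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $(q_k,c_k)$ for a sequence $\delta_k\to0$. The $c_k$ have length at most $2\ell$. So a subsequence converges uniformly to a path $c$ between zeros for $q_0$, whose projection meets $G$. Along $c$ the imaginary part of $e^{-i\psi}\int\lambda$ is constant and the real part does not decrease. Hence $c$ is a chain of saddle connections of direction $\psi$. One of them meets $G$ and so is not a pole loop. This gives $\hgt(c)\ge\ell$.

For large $k$ the path $c_k$ is homotopic, with fixed ends, to the continuation of $c$ to the spectral curve of $q_k$. The period $2\int_c\lambda=\oint_{c-\iota c}\lambda$ is holomorphic in $q$, so $\hgt(c_k)\ge\ell-C|q_k-q_0|$. This is a contradiction once $1/\delta_k>C$.
\end{proof}

\section{Local description of the solutions}\label{sec:local}

We need two facts about the harmonic metric. It makes $L_+$ and $L_-$ almost orthogonal and almost parallel, and it induces a flat connection on $L_+$.

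\begin{lemma}\label{lem:decouple}
There is an absolute constant $C$ such that $|\varphi-\varphi^*|+R^{-1}|d_A\varphi|\le Ce^{-Rr}$ wherever $Rr\ge1$.
\end{lemma}

\begin{proof}
Work on the immersed disc $|w|<\rho=Rr$ around the point, where $w=R\int\lambda$. Write $d_A=D_w\,dw+D_{\bar w}\,d\bar w$. The equations are $D_{\bar w}\varphi=0$ and $[D_w,D_{\bar w}]=-[\varphi,\varphi^*]$. At each point there is a unitary frame in which $\varphi=\left(\begin{smallmatrix}1&\nu\\0&-1\end{smallmatrix}\right)$. The function $u=|\varphi|^2-2=|\nu|^2=\frac12|\varphi-\varphi^*|^2$ satisfies
\begin{equation}\label{eq:bochner}
\Delta u=4|D_w\varphi|^2+4\big|[\varphi,\varphi^*]\big|^2=4|D_w\varphi|^2+32u+8u^2.
\end{equation}
On a disc of radius $s$ the function $U=3s^2/(s^2-|w|^2)^2$ satisfies $\Delta U\le8U^2$ and blows up at the boundary. The maximum principle on discs of radius $\frac14$ gives $u\le48$ for $|w|\le\rho-\frac14$. A second comparison, with $Ce^{-2\rho}(\cosh(4\Re w)+\cosh(4\Im w))$, gives $u\le Ce^{-2\rho}$ for $|w|\le\frac34$.

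Let $y=|D_w\varphi|^2$. Integrating \eqref{eq:bochner} against a cutoff function gives $\int_{|w|\le1/2}y\le Ce^{-2\rho}$. We have $D_{\bar w}D_w\varphi=[[\varphi,\varphi^*],\varphi]$ and $D_w\varphi^*=0$, and $\varphi$ is bounded. So the covariant Laplacian of $D_w\varphi$ is $O(|D_w\varphi|)$, and $\Delta y\ge-Cy$. By \eqref{eq:bochner} the function $y+Cu$ is subharmonic, and the mean value inequality gives $y(0)\le Ce^{-2\rho}$.
\end{proof}

Let $\nabla^\circ=d_A+\frac12\varphi\,d_A\varphi$ be the diagonal part of $d_A$ with respect to $L_+\oplus L_-$. Then
\begin{equation}\label{eq:split}
\nabla=\nabla^\circ+\Lambda\varphi+B,\qquad B=-\tfrac12\varphi\,d_A\varphi+R\zeta\bar\lambda(\varphi^*-\varphi).
\end{equation}
Where $Rr\ge1$, the lemma shows that $\nabla^\circ$ is unitary up to $O(Re^{-Rr})$, and that $B$ and its diagonal entries satisfy
\begin{equation}\label{eq:B}
|B|\le C(1+|\zeta|)Re^{-Rr},\qquad|B_{\pm\pm}|\le C|\zeta|Re^{-Rr}.
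\end{equation}

\begin{lemma}\label{lem:eta}
The difference $\eta=\nabla^\circ|_{L_+}-\nabla^\infty$ is a holomorphic $1$-form on the compact curve $\Sigma$.
\end{lemma}

\begin{proof}
The projection $\Pi=\frac12(1+\varphi)$ is holomorphic, so $\eta$ and $d_A\Pi$ have type $(1,0)$. The curvature of $\nabla^\circ|_{L_+}=\Pi d_A$ is $\Pi(F_A+d_A\Pi\wedge d_A\Pi)\Pi$. It vanishes because $\Pi[\varphi,\varphi^*]\Pi=0$. Hence $\eta$ is holomorphic on $\Sigma^\circ$.

At a zero choose a coordinate and a holomorphic frame with $\Phi=\left(\begin{smallmatrix}0&1\\z&0\end{smallmatrix}\right)dz$, and put $z=t^2$. Then $e=(1,t)$ generates $L_+$, and $\Pi(x_1,x_2)=\frac12(x_1+x_2/t)e$. Since $d_Ae=(0,dt)+O(t)\,dt$, we get $\nabla^\circ e=(\frac1{2t}+O(1))\,dt\otimes e$. So $\eta$ is regular there.

Near a puncture let $|\cdot|_\infty$ be a $\nabla^\infty$-parallel metric on $L_+$. The function $\chi=\log(|\cdot|_h/|\cdot|_\infty)$ is bounded. Moreover $\Re\eta=d\chi+O(Re^{-Rr})$, and $r$ grows linearly along the cylinder. So $\Re\eta$ has period zero around the puncture and has a bounded harmonic primitive. The singularity is therefore removable.
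\end{proof}

\section{Construction of the coordinates}\label{sec:coord}

We now choose the decoration and find the limits of the coordinates at $\zeta=0$ and $\zeta=\infty$. Throughout, $\psi=\arg\zeta$ and $N=|\zeta|+|\zeta|^{-1}$, so that $\Re\int_c\Lambda=RN\hgt(c)$.

\subsection{The small flat sections}

A line transverse to $L_-$ is the graph of some $f\in\Hom(L_+,L_-)$, called its \emph{slope}. By \eqref{eq:split} the line is flat if and only if
\[
\nabla^\circ f=(2\Lambda+B_{++}-B_{--})f+fB_{+-}f-B_{-+}.
\]
Consider a unit speed path in $\{Rr\ge1\}$ whose direction differs from $\psi$ by $\beta$. By \eqref{eq:B}, solutions of norm at most $1$ satisfy, almost everywhere along the path,
\begin{equation}\label{eq:ric}
|f|'\ge R\big(2N|f|\cos\beta-\varepsilon\big),\qquad|f_1-f_2|'\ge R\big(2N\cos\beta-\varepsilon\big)|f_1-f_2|.
\end{equation}
Here $\varepsilon=C(1+|\zeta|)e^{-Rr}$ with an absolute constant $C$. Fix an absolute constant $K\ge1$ such that $\varepsilon\le N/4$ wherever $Rr\ge K$. A path is \emph{admissible} if $Rr\ge K$ and $|\beta|\le\frac\pi3$ along it.

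\begin{lemma}\label{lem:ric}
If a flat line has $|f|\le\frac12$ at the end of an admissible path, then $|f|\le\frac12$ along the whole path. Along an admissible path defined on $[0,\infty)$ there is exactly one flat line with $|f|\le\frac12$ throughout. It satisfies $|f|\le C|\zeta|$ and depends holomorphically on $\zeta$.
\end{lemma}

\begin{proof}
The first claim holds because $|f|'>0$ when $|f|=\frac12$. By \eqref{eq:ric}, backward transport over a length $T$ contracts the disc $|f|\le\frac12$ by a factor of at most $e^{-RNT/2}$. This proves uniqueness. It also shows that the backward transports of $L_+$ from time $T$ converge as $T\to\infty$, uniformly in $\zeta$, which proves existence and holomorphy. Finally $|f|\le\sup\varepsilon/N\le C|\zeta|$, since otherwise \eqref{eq:ric} would force $|f|$ to grow beyond $\frac12$.
\end{proof}

Let $\vartheta$ be generic and let $\zeta$ lie in the sector $V_\vartheta=\{|\arg\zeta-\vartheta|<\frac\pi6\}$. Over the cylinder at a pole $p$ take the sheet on which the rays run into the puncture. Far out on this sheet the rays are admissible, so the lemma selects a line $S_p$ at each point.

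\begin{lemma}\label{lem:small}
The lines $S_p$ form a decoration. Their flat sections are exactly the flat sections that decay along the rays into $p$, that is, the small flat sections of \cite{GMN13a,Hol21}. The holonomy of $S_p$ around $p$ is that of $\nabla^\infty+\Lambda$, namely
\begin{equation}\label{eq:mono}
\exp\big(-2\pi i(R\sigma/\zeta+\alpha-R\zeta\bar\sigma)\big),
\end{equation}
where $\sigma=\pm\sigma_p$ and $\alpha$ are the residues of $\lambda$ and $\nabla^\infty$ at the puncture.
\end{lemma}

\begin{proof}
Take two nearby rays. From any point of the first, an admissible segment of direction $\vartheta\pm\frac\pi6$ leads to the second. So the flat line selected by the second ray has $|f|\le\frac12$ all along the first, and the two lines agree by uniqueness. Thus $S_p$ is flat.

Projection to $L_+$ identifies a flat line of slope $f$ with $L_+$, equipped with the connection
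\begin{equation}\label{eq:conn}
\nabla^\infty+\Lambda+\eta+B_{++}+B_{+-}f.
\end{equation}
By \eqref{eq:B} the flat sections of $S_p$ decay exponentially along the rays. Those of $E/S_p$ grow, because $\det E$ is unitary. The integrals of the last three terms of \eqref{eq:conn} over a circle tend to zero as the circle recedes into the cylinder. This gives \eqref{eq:mono}.
\end{proof}

From now on we use this decoration. We write $a$ for the slope of $S$ and put $b=\iota^*a$. In a local frame $e_\pm$ of $L_\pm$, the lines $S$ and $\iota^*S$ are spanned by $e_++ae_-$ and $be_++e_-$.

\begin{lemma}\label{lem:slope}
Let $\vartheta$ be generic for $q_0$. For $q$ near $q_0$, large $R$ and all $\zeta\in V_\vartheta$,
\[
|a|\le\min(\tfrac12,C|\zeta|)\qquad\text{wherever }Rr\ge2K.
\]
This includes the one-sided limits of $a$ on $W$. In particular $|ab|\le\frac14$ there, and the decoration is transverse.
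\end{lemma}

\begin{proof}
Let $x$ lie in a closed strip. Go from $x$ in direction $\vartheta\pm\frac\pi6$ to the midline, and then follow the midline into the puncture. On the first piece the distance to the zero on the nearer boundary line stays at least $\sin\frac\pi6=\frac12$ times its initial value. It follows that $r\ge\frac12\min(r(x),H_0)$ along the whole path, where $H_0$ is the least width of a strip. So the path is admissible if $Rr(x)\ge2K$ and $RH_0\ge2K$, and Lemma \ref{lem:ric} applies.
\end{proof}

\begin{remark}\label{rem:allR}
Fix any $R>0$, any point of $\cM'$ and a generic angle. Along the midlines, \eqref{eq:ric} holds for $|\zeta|\le1$ with some constant in place of $\varepsilon$. This constant is less than $N/4$ for small $|\zeta|$, and then the same argument gives transversality. By holomorphy the coordinates are defined at this point for all $\zeta\in V_\vartheta$ outside a discrete set.
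\end{remark}

\subsection{The limits at \texorpdfstring{$\zeta=0$ and $\zeta=\infty$}{zero and infinity}}

\begin{proposition}\label{prop:limits}
In the situation of Lemma \ref{lem:slope} there is a holomorphic logarithm $\xi_\gamma=\xi^\vartheta_\gamma$ of $\cX^\vartheta_\gamma/\cX^\semi_\gamma$ on $V_\vartheta$ which has finite limits at $0$ and $\infty$, with
\[
\xi_\gamma(0)=\oint_\gamma\eta,\qquad\Re\xi_\gamma(\infty)=-\Re\oint_\gamma\eta.
\]
For fixed $R$ the convergence at $0$ is uniform in the point of $\cM$.
\end{proposition}

\begin{proof}
Take $\gamma$ transverse to $W$. Off $W$ a flat section of $\cL$ has the form $y(e_++ae_-)$, where $ye_+$ is flat for \eqref{eq:conn} with $f=a$. Across $W$ its image in $E/\iota^*S$ is continuous, so $y(1-ab)$ is continuous. Writing $[\,\cdot\,]_x$ for the jump at $x$, we may therefore put
\[
\xi_\gamma=\oint_\gamma(\eta+B_{++}+B_{+-}a)+\sum_{x\in\gamma\cap W}[\log(1-ab)]_x.
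\]
By \eqref{eq:B} and Lemma \ref{lem:slope} this is $\oint_\gamma\eta+O(|\zeta|)$ as $\zeta\to0$.

The metric $h$ pairs $\nabla(\zeta)$ with $\nabla(\zeta')$, where $\zeta'=-1/\bar\zeta\in V_{\vartheta+\pi}$. So $S_p^\perp$ is flat for $\nabla(\zeta')$. It is paired with $E/S_p$, hence its flat sections decay, and it is the decoration for $(\vartheta+\pi,\zeta')$. Passing to $\vartheta+\pi$ also exchanges the two sheets over $P_p$. Thus $h$ pairs the two bundles $\cL$, which gives the reality condition
\[
\cX^\vartheta_\gamma(\zeta)\,\overline{\cX^{\vartheta+\pi}_\gamma(\zeta')}=1.
\]
The same identity holds for $\cX^\semi$. So $\xi^\vartheta_\gamma(\zeta)+\overline{\xi^{\vartheta+\pi}_\gamma(\zeta')}$ is a constant in $2\pi i\mathbb{Z}$, and the claim at $\infty$ follows.
\end{proof}

\section{A Riemann--Hilbert problem with finitely many rays}\label{sec:RH}

This section proves the estimate for the coordinates. We first bound the change of $\xi_\gamma$ between two nearby angles, and then recover $\xi_\gamma$ from these changes. Put
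\[
\cU_R=\{|q-q_0|<1/R\}\subset\cM,\qquad\kappa_R=R^{-1/2}e^{-4R\ell}.
\]
The parameter $R$ is large and $\gamma$ is one of the curves $\gamma_j$. Constants may depend on $q_0$, the curves and the angles. They do not depend on $R$, on $\zeta$ or on the point of $\cU_R$.

\subsection{The jumps}

\begin{proposition}\label{prop:jump}
Let $\psi$ and $\delta$ be as in Lemma \ref{lem:height}, and let $\vartheta,\vartheta'\in(\psi-\delta,\psi+\delta)$ be generic for $q_0$. Then on $\cU_R$
\[
|\xi^{\vartheta'}_\gamma(\zeta)-\xi^\vartheta_\gamma(\zeta)|\le e^{-N(2R\ell-C)}\qquad\text{for }\arg\zeta=\psi.
\]
\end{proposition}

\begin{proof}
Assume $\vartheta\ne\vartheta'$. Primes refer to $\vartheta'$, and $X\lesssim Y$ means $X\le e^{CN}Y$. Perturb $\gamma$, keeping its projection in $G$, so that it crosses $W,\iota W,W',\iota W'$ transversally and at distinct points. This persists for $q$ near $q_0$.

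A straight segment $c$ of bounded length splits into boundedly many pieces. On each piece either $r$ is bounded below by a positive constant, or $r(c(t))\ge|t-t_0|$ for some $t_0$. So $\int_cR\varepsilon\le CN$. If $c$ is admissible and two flat lines have slopes of norm at most $\frac12$ at its end, then \eqref{eq:ric} gives
\begin{equation}\label{eq:contract}
|f_1-f_2|(\text{start})\lesssim e^{-2RN\hgt(c)}\,|f_1-f_2|(\text{end}).
\end{equation}

\emph{Step 1: crossing a wall.} Let $y\in W$ project into a fixed compact subset of $\cC'$ without zeros, and let $c_y$ be the ray from $y$ to its zero. Remove the last $2K/R$ of its length. Lemma \ref{lem:slope} allows us to apply \eqref{eq:contract} to the two one-sided limits of $S$ along the rest. The removed piece costs a factor of at most $e^{4KN}$, so
\begin{equation}\label{eq:wall}
|[a]_y|\lesssim e^{-2RN\hgt(c_y)}.
\end{equation}

\emph{Step 2: changing the angle.} Let $x\in\gamma\cap\iota W$. A segment $c_0$ of direction $\vartheta$ leads from a zero to $x$. By \eqref{eq:wall} at $\iota x$ we have $|[b]_x|\lesssim e^{-2RN\hgt(c_0)}$.

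Follow the $\vartheta'$-ray from $x$ up to height $\ell$. As $x\notin W'$, this segment keeps a fixed distance from the zeros. It crosses $W$ at boundedly many points $y_1,\dots,y_m$. Transport back to $x$ the line $S$ from each of the $m+1$ pieces of the segment, and then the line $S'$ from its end. The resulting list of slopes begins with $a(x)$ and ends with $a'(x)$. Estimating consecutive differences by \eqref{eq:contract} and \eqref{eq:wall} gives
\[
|a-a'|(x)\lesssim e^{-2RN\ell}+\sum_{k=1}^me^{-2RN\hgt(c_k)},
\]
where $c_k$ runs from $x$ to $y_k$ and then along the wall to its zero. The path $c_0$ followed by $c_k$ joins two zeros, passes through $x\in\gamma$, and has only the directions $\vartheta$ and $\vartheta'$. By Lemma \ref{lem:height} its height is at least $\ell-C/R$. Hence
\begin{equation}\label{eq:product}
|a-a'|(x)\cdot|[b]_x|\lesssim e^{-2RN\ell}.
\end{equation}

\emph{Step 3: the holonomy.} Along $\gamma$ take nonzero flat sections $s,t,s'$ of $\cL,\iota^*\cL,\cL'$, and view them as piecewise flat sections of $S,\iota^*S,S'\subset E$. The function $(s'\wedge t)/(s\wedge t)$ is piecewise constant, and one circuit multiplies it by $\cX_\gamma/\cX'_\gamma$. By \eqref{eq:det} its denominator is continuous. So it jumps only where $t$ or $s'$ does, that is, on $\iota W$ and on $W'$. Off the walls it equals $(1-a'b)/(1-ab)$ times the ratio of the $L_+$-components of $s'$ and $s$. At $x\in\gamma\cap\iota W$, where $b$ jumps from $b_-$ to $b_+$, it is therefore multiplied by
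\[
\frac{(1-a'b_+)(1-ab_-)}{(1-ab_+)(1-a'b_-)}=1+\frac{(a-a')(b_+-b_-)}{(1-ab_+)(1-a'b_-)}.
\]
By \eqref{eq:product} this factor differs from $1$ by $\lesssim e^{-2RN\ell}$. At $x\in\gamma\cap W'$ the image of $s'$ in $E/\iota^*S'$ is continuous. So the factor is the ratio of the two values of $(1-a'b)/(1-a'b')$, which is $1+O(|b-b'|\,|[a']_x|)$. It obeys the same bound, by Step 2 at $\iota x$ with $\vartheta$ and $\vartheta'$ exchanged.

Thus $\xi'_\gamma-\xi_\gamma$ is within $e^{-N(2R\ell-C)}$ of $2\pi i\mathbb{Z}$. It is continuous in $\zeta$ and tends to $0$ as $\zeta\to0$, which proves the claim.
\end{proof}

\subsection{The Cauchy integral}

\begin{proposition}\label{prop:sup}
Let $\vartheta$ be generic for $q_0$. Then $|\xi^\vartheta_\gamma(\zeta)|\le C\kappa_R$ on $\cU_R$, for $\arg\zeta=\vartheta$ and for $\zeta=0$.
\end{proposition}

\begin{proof}
Lemma \ref{lem:height} gives an open arc $J_\psi$ centered at each angle $\psi$. Shrink the arcs so that $\vartheta\in J_\psi$ only for $\psi=\vartheta$, and so that for $q$ near $q_0$ all angles in $J_\vartheta$ give the same polygons. On the ray $\arg\zeta=\vartheta$ these angles also give the same decoration, by the uniqueness in Lemma \ref{lem:ric}, and hence the same $\xi_\gamma$.

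Take a minimal subcover of the circle, with centers $\psi_0=\vartheta,\psi_1,\dots,\psi_m$ in cyclic order. Consecutive arcs overlap. So we can choose a generic $\vartheta_k\in J_{\psi_k}\cap J_{\psi_{k+1}}$ strictly between $\psi_k$ and $\psi_{k+1}$. Define $\xi$ to be $\xi^{\vartheta_k}_\gamma$ on the sector between $\psi_k$ and $\psi_{k+1}$, whose closure in $\mathbb{C}^\times$ lies in $V_{\vartheta_k}$. This function extends holomorphically across the ray $\arg\zeta=\vartheta$, where it equals $\xi^\vartheta_\gamma$. By Proposition \ref{prop:limits} it is bounded and has the same limit $\xi(0)$ in every sector. Cauchy's formula with the kernel $\frac1{\tau-\zeta}-\frac1\tau$, summed over the sectors, gives
\[
\xi(\zeta)-\xi(0)=\frac1{2\pi i}\sum_{k=1}^m\int_{e^{i\psi_k}\mathbb{R}_{>0}}\big(\xi^{\vartheta_k}_\gamma-\xi^{\vartheta_{k-1}}_\gamma\big)(\tau)\,\frac\zeta{\tau-\zeta}\,\frac{d\tau}\tau.
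\]
For $\arg\zeta=\vartheta$ the factor $\zeta/(\tau-\zeta)$ is bounded. Put $|\tau|=e^t$, and use Proposition \ref{prop:jump} together with $\cosh t\ge1+t^2/2$. This gives
\[
|\xi(\zeta)-\xi(0)|\le C\int_{-\infty}^\infty e^{-(4R\ell-C)\cosh t}\,dt\le C\kappa_R.
\]

It remains to bound $\xi(0)=\oint_\gamma\eta$. Letting $\zeta\to\infty$ and using Proposition \ref{prop:limits}, we find $|\Re\oint_{\gamma_j}\eta|\le C\kappa_R$ for all $j$. A holomorphic form on $\Sigma$ is determined by the real parts of its periods. So by Lemma \ref{lem:eta}
\begin{equation}\label{eq:period}
\Im\xi_{\gamma_j}(0)=\sum_kM_{jk}(q)\,\Re\xi_{\gamma_k}(0),
\end{equation}
where the real matrix $M(q)$ is smooth in $q$ and independent of $R$. Hence $|\xi_{\gamma_j}(0)|\le C\kappa_R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coord}]
The group $H_1(\Sigma^\circ;\mathbb{Z})$ is generated by the $\gamma_j$ and by small loops around the zeros and punctures. Proposition \ref{prop:sup} covers the $\gamma_j$. On the small loops $\cX_\gamma=\pm\cX^\semi_\gamma$, by \eqref{eq:det} and \eqref{eq:mono}.
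\end{proof}

\section{The twistorial hyperk\"ahler metric}\label{sec:metric}

We first identify the form $\varpi$ built from the coordinates, and then compare it with the semiflat form. By \eqref{eq:det} and \eqref{eq:mono} the coordinates of small loops are locally constant on $\cM'$, so definition \eqref{eq:varpi} applies.

\subsection{The holomorphic symplectic form}

\begin{proposition}\label{prop:darboux}
Let $R>0$. Take a point of $\cM'$, a generic angle $\vartheta$ and $\zeta\in V_\vartheta$ for which the decoration is transverse. Near this point the $\cX_\gamma(\zeta)$ are $I_\zeta$-holomorphic, and $\varpi(\zeta)=\varpi_{L^2}(\zeta)$.
\end{proposition}

\begin{proof}
Suppose first that none of the numbers \eqref{eq:mono} is $\pm1$. Then $S_p$ is the eigenline of the monodromy around $p$ for a fixed simple eigenvalue, so it varies smoothly on $\cM$. We may use the same polygons $P_p$ at all nearby points. Extend $S_p$ flatly over $P_p\setminus\{p\}$ and slightly beyond its sides.

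Let $v$ be a tangent vector. The derivative $\dot S_p$ is a section of the flat line bundle $\Hom(S_p,E/S_p)$. Differentiating the flatness equation shows that $\nabla\dot S_p$ is the form induced by $-\dot\nabla$, which decays exponentially along the cylinder at $p$. This line bundle has holonomy $\ne1$ around the cylinder. Transport along a circle distorts norms by a bounded factor, because $\nabla-d_A$ is bounded there. Integrating around the circles shows that $\dot S_p$ decays exponentially too.

Choose a traceless endomorphism $u$ of $E$ over $\cC'$ which induces $\dot S_p$ near each polygon $P_p$. This is possible locally: at most three of the lines occur near any point, they are distinct by transversality, and $\mathfrak{sl}_2$ moves three distinct lines independently. A partition of unity makes the choice global. Far out in the cylinder we take for $u$ the lift of $\dot S_p$ to $\Hom(S_p,S_p^\perp)$. Then $u$ and $\nabla u$ decay exponentially.

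After the infinitesimal gauge transformation $u$ the lines $S_p$ are stationary, and the derivative of the connection is $\Xi=\dot\nabla+\nabla u$. So $\Xi$ preserves $S_p$ near $P_p$. Near a zero it preserves three distinct lines and is traceless, so it vanishes. The gluing maps of $\cL$ are stationary as well. Hence the forms induced by $\Xi$ on $S_p$ and $E/S_p$ fit together to a closed form $\omega$ on the punctured spectral curve, which is the derivative of the connection of $\cL$. It represents $d\log\cX(v)$ and decays exponentially at the punctures.

For two tangent vectors the matrices $\Xi_1$ and $\Xi_2$ are simultaneously triangular at every point. Their diagonal entries are the values of $\omega_1$ and $\omega_2$ on the two sheets. Therefore
\[
\int_\Sigma d\log\cX(v_1)\wedge d\log\cX(v_2)=\int_\Sigma\omega_1\wedge\omega_2=\int_\cC\tr(\Xi_1\wedge\Xi_2)=\int_\cC\tr(\dot\nabla_1\wedge\dot\nabla_2).
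\]
The outer equalities are Stokes' theorem, and the exponential decay removes the boundary terms. For the last one, the integrands differ by $d\tr(u_1\Xi_2-u_2\dot\nabla_1)$. This proves $\varpi=\varpi_{L^2}$. Replacing $v$ by $I_\zeta v$ multiplies $\dot\nabla$ by $i$, and hence also $\dot S_p$ and the class of $\omega$. This proves holomorphy.

The excluded values of $\zeta$ form a discrete set which is the same at all nearby points of $\cM$. Far out in the cylinder the slope of $S_p$ is holomorphic in $\zeta$. Cauchy's formula on a small circle shows that it is jointly smooth in $\zeta$ and the point of $\cM$ at the excluded values too. Both claims extend to these values by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, part 1]
By Remark \ref{rem:allR}, at every point of $\cM'$ the form $\varpi(\zeta)$ with $\vartheta=\arg\zeta$ is defined for a dense set of $\zeta$. By Proposition \ref{prop:darboux} it extends to all of $\mathbb{C}^\times$ as the family of holomorphic symplectic forms of the hyperk\"ahler metric $g_{L^2}$. By \eqref{eq:recover} the metric determined by $\varpi$ is $g_{L^2}$.
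\end{proof}

\subsection{Comparison with the semiflat metric}

We use the gradient estimate of Cheng and Yau \cite{CY75} in the following form. Let $F$ be harmonic on a relatively compact ball $B(x,\rho)$ in a Riemannian manifold of nonnegative Ricci curvature. Then
\begin{equation}\label{eq:CY}
|dF|(x)\le C\rho^{-1}\sup_{B(x,\rho)}|F|,
\end{equation}
where $C$ depends only on the dimension. Hyperk\"ahler metrics are Ricci-flat, so this applies to $g_{L^2}$ with a constant independent of $R$.

\begin{proof}[Proof of Theorem \ref{thm:main}, part 2]
Fix a generic angle $\vartheta$ for $q_0$. Let $x$ be a point of the fiber over $q_0$, and write $|v|$ for the norm in $g_{L^2}$.

\emph{A ball in $\cU_R$.} Fix a small closed disc in $\cC'$ away from the zeros of $q_0$. By Lemma \ref{lem:decouple} we have $|\Phi|\le C$ on this disc, so $|\dot q|=|\tr(\Phi\dot\Phi)|\le C|\dot\Phi|$ there. The $L^2$-norm over the disc is a norm on the finite-dimensional space of all $\dot q$. Hence on $\cU_R$
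\begin{equation}\label{eq:dq}
|dq(v)|\le C\|\dot\Phi\|\le CR^{-1/2}|v|.
\end{equation}
So for some fixed $c>0$ the ball $B(x,cR^{-1/2})$ lies in $\cU_R$. It is relatively compact because $\cM'\to\cB'$ is proper.

\emph{Harmonic functions.} Let $\gamma=\gamma_j$ and $\arg\zeta=\vartheta$. By Proposition \ref{prop:sup}, $\xi_\gamma(\zeta)$ is the principal logarithm of $\cX_\gamma/\cX^\semi_\gamma$, so it is smooth on $\cU_R$. Locally
\[
\xi_\gamma(\zeta)+i\theta_\gamma=\log\cX_\gamma(\zeta)-\tfrac R\zeta\pi Z_\gamma-R\zeta\pi\overline{Z_\gamma}.
\]
The three terms on the right are holomorphic for $I_\zeta$, $I$ and $-I$ respectively. The metric $g_{L^2}$ is K\"ahler for each of these, so the left side is harmonic. So is its uniform limit $\xi_\gamma(0)+i\theta_\gamma$. As $\theta_\gamma$ is real, the functions
\[
\xi_\gamma(\zeta)-\xi_\gamma(0)\qquad\text{and}\qquad\Re\xi_\gamma(0)
\]
are harmonic on $\cU_R$. They are $O(\kappa_R)$ by Proposition \ref{prop:sup}. By \eqref{eq:CY} their gradients at $x$ are $O(R^{1/2}\kappa_R)$. Differentiating \eqref{eq:period} and using \eqref{eq:dq} gives the same bound for the gradient of $\Im\xi_\gamma(0)$. Adding these bounds, we obtain in $H^1(\Sigma;\mathbb{C})$
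\[
\|d\log\cX(v)-d\log\cX^\semi(v)\|\le CR^{1/2}\kappa_R\,|v|\qquad\text{for }v\in T_x\cM.
\]

\emph{The metrics.} Take $\zeta=e^{i\vartheta}$. By \eqref{eq:sf} we have $\|d\log\cX^\semi(v)\|=2\pi R^{1/2}|v|_\semi$, and $I$ is an isometry for both metrics. So \eqref{eq:recover}, \eqref{eq:varpi} and Proposition \ref{prop:darboux} give
\[
\big||v|^2-|v|_\semi^2\big|=\big|\Re(\varpi-\varpi^\semi)(v,Iv)\big|\le C\kappa_R|v|\,|v|_\semi+C\kappa_R^2|v|^2\le C\kappa_R\big(|v|^2+|v|_\semi^2\big).
\]
For large $R$ this implies $|v|^2\le2|v|^2_\semi$, and then $\big||v|^2-|v|_\semi^2\big|\le C\kappa_R|v|^2_\semi$. This is the asserted inequality. The bound $O(e^{-2\pi R|Z_\mu|})$ follows from \eqref{eq:rate}.
\end{proof}

\end{document}
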